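\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}
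\newcommand{\id}{\mathrm{id}}
\newcommand{\en}{\mathrm{en}}
\newcommand{\triv}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\bt}{\mathbf t}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{The $p$-adic limit of the categories $\Rep(GL_N)$ and its universal property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic $p>0$ we attach a tensor category $\cV_t$ to every $p$-adic integer $t$. We prove that exact tensor functors out of $\cV_t$ classify the objects of $p$-adic dimension $t$ which have exact Koszul complexes and infinite rank. This extends the theorem of Entova-Aizenbud, Hinich and Serganova to positive characteristic, and supplies the universal property predicted by Etingof, Harman and Ostrik. We then show that an object of a Frobenius exact category comes from exactly one member of a family of categories indexed by $(\Z_p\sqcup\N)^{p-1}$, provided its $p$-th tensor power satisfies a necessary condition which is empty for $p=2$. No assumption on growth is made. We also identify $\cV_t$ with the categories that Deligne defined by means of ultraproducts.
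\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Fix an algebraically closed field $k$ of characteristic $p>0$. This paper describes all exact tensor functors out of a certain tensor category $\cV_t$ over $k$, which depends on a $p$-adic integer $t$. Such a functor is the same thing as an object of $p$-adic dimension $t$ whose Koszul complexes are exact and whose rank is infinite.

Over $\mathbb C$ the corresponding statement is the main result of Entova-Aizenbud, Hinich and Serganova \cite{EHS}. For an integer $t$ they found a tensor category which is universal for the $t$-dimensional objects killed by no Schur functor. They also showed that each of the remaining $t$-dimensional objects comes from exactly one category $\Rep(GL(m|n))$.

\subsection{}
That result has since grown into a general theory of abelian envelopes, see \cite{C2,FG}. By the work of Coulembier \cite{C3} and of Barbieri-Viale and Kahn \cite{BK}, the objects of tensor categories are classified, in any characteristic, by some set of universal categories. These existence theorems do not determine the set, nor do they tell which object belongs to which category.

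In characteristic $p$, candidates were proposed by Deligne. For an ultrafilter $\fU$ on $\N$ he took the category generated by the natural representation inside the ultraproduct of the categories $\Rep(GL_N)$. He conjectured that it depends only on the $p$-adic limit $t$ of $N$ along $\fU$; Harman \cite{H} proved the analogous conjecture for symmetric groups. Etingof, Harman and Ostrik \cite[Section 1]{EHO} introduced $p$-adic dimensions and predicted that Deligne's category classifies the ``good'' objects of $p$-adic dimension $t$. They left open what ``good'' should mean, and we know of no later answer.

\subsection{}
Let $\Rep^d(GL_N)$ be the category of modules whose weights $\mu$ satisfy $\sum|\mu_i|\le d$. We show that it does not depend on $N$ once $N$ is large and $p$-adically close to $t$. The category $\cV_t$ is the union over $d$ of these stable categories. The natural representations define an object $V_t\in\cV_t$.

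For an object $X$ of a tensor category, let $\Lambda^nX$ be the image of the antisymmetrizer on $X^{\otimes n}$, and let $X^{(j)}$ be the image of $\Gamma^{p^j}X\to S^{p^j}X$. We call $X$ \emph{Koszul} if the complexes
\begin{equation}\label{eq:koszul}
K_n(X):\quad 0\to\Lambda^nX\to\Lambda^{n-1}X\otimes S^1X\to\dots\to\Lambda^1X\otimes S^{n-1}X\to S^nX\to0
\end{equation}
and $K_n(X^*)$ are exact for all $n\ge1$. We say that $X$ has \emph{infinite rank} if $\Lambda^rX^{(j)}\neq0$ for all $r,j\ge 0$. Define $\binom tn\in\F_p$ by $(1+z)^t=\sum_n\binom tnz^n$.

\begin{introtheorem}\label{thm:A}
Let $t\in\Z_p$ and let $\cT$ be any tensor category over $k$. Evaluation at $V_t$ is an equivalence from the groupoid of exact tensor functors $\cV_t\to\cT$ to the groupoid of Koszul objects $X\in\cT$ of infinite rank such that $\dim\Lambda^nX=\binom tn$ for all $n$.
\end{introtheorem}

In characteristic zero every object is Koszul, so this condition is invisible in \cite{EHS}. Here it cannot be omitted, see Remark \ref{rem:example}. Infinite rank takes the place of the condition on Schur functors.

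The proof in \cite{EHS} splits epimorphisms by tensoring them with suitable objects. Ours rests instead on three facts.
\begin{itemize}
\item Strict polynomial functors can be evaluated exactly on a Koszul object.
\item Partial traces on the exterior powers of such an object are determined by the numbers $\dim\Lambda^nX$.
\item If the rank is large, the contractions between copies of $X$ and of $X^*$ form a regular sequence.
\end{itemize}

\subsection{}
Our second result corresponds to the classification in \cite[Theorem 2]{EHS}. Recall that a pre-Tannakian category is \emph{Frobenius exact} if its Frobenius functor is exact \cite{CEO}; semisimple categories are examples. Let $L_1,\dots,L_{p-1}$ be the simple objects of the Verlinde category $\Ver_p$. An object $X$ is \emph{of Verlinde type} if the enhanced Frobenius twist $\Fr^{\en}(X)$ involves only those representations of $\fS_p$ which occur for the $L_i$ (see Subsection \ref{ss:frob}). In a Frobenius exact category this is automatic if $p=2$, and also if the category has moderate growth.

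Put $\T=\Z_p\sqcup\{[0],[1],[2],\dots\}$, $\cV_{[n]}=\Rep(GL_n)$ and $V_{[n]}=k^n$. For $\bt=(t_1,\dots,t_{p-1})\in\T^{p-1}$ set
\begin{gather*}
\cW_\bt=\cV_{t_1}\boxtimes\dots\boxtimes\cV_{t_{p-1}}\boxtimes\Ver_p,\qquad
X_\bt=\bigoplus_{i=1}^{p-1}V_{t_i}\otimes L_i,\\
\cV_\bt=\Rep_{\cW_\bt}(GL(X_\bt),\epsilon).
\end{gather*}
The notation $\Rep_\cT(GL(X),\epsilon)$ is recalled in Subsection \ref{ss:env}. Write $V_\bt\in\cV_\bt$ for the tautological representation.

\begin{introtheorem}\label{thm:B}
Let $X$ be an object of a Frobenius exact pre-Tannakian category $\cT$.
\begin{enumerate}[label=(\alph*)]
\item If $X$ is of Verlinde type, there is exactly one $\bt\in\T^{p-1}$ for which an exact tensor functor $\cV_\bt\to\cT$ takes $V_\bt$ to $X$. The functor is unique up to a unique isomorphism compatible with the identification of its value with $X$. It induces an equivalence $\cV_\bt\simeq\Rep_\cT(GL(X),\epsilon)$.
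\item If $X$ is not of Verlinde type, no such functor exists for any $\bt$.
\end{enumerate}
\end{introtheorem}

Thus for $p=2$ every object of a Frobenius exact category comes from exactly one of the categories $\Rep(GL_n)$ and $\cV_t$. For categories of moderate growth, part (a) can be deduced from the main theorem of \cite{CEO}, and then no $t_i$ lies in $\Z_p$. The new case is that of superexponential growth. For odd $p$ we do not settle whether Frobenius exactness forces Verlinde type; compare \cite[Question 7.3]{CEO} and \cite{C4}.

\subsection{}
The category $\cV_t$ has two further descriptions. The first confirms Deligne's conjecture for general linear groups. The second is parallel to \cite[Corollary 3]{EHS}.

\begin{introcorollary}\label{cor:C}
\begin{enumerate}[label=(\alph*)]
\item Let $\fU$ be a nonprincipal ultrafilter on $\N$ with $p$-adic limit $t$. The tensor subcategory of $\prod_\fU\Rep(GL_N)$ generated by $(k^N)_N$ is obtained from $\cV_t$ by extending scalars to the ultrapower of $k$.
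\item If $\cT$ is pre-Tannakian and $X\in\cT$ is as in Theorem \ref{thm:A}, then $\cV_t\simeq\Rep_\cT(GL(X),\epsilon)$. In particular
$\cV_{t_1+t_2}\simeq\Rep_{\cV_{t_1}\boxtimes\cV_{t_2}}(GL(V_{t_1}\oplus V_{t_2}),\epsilon)$ for $t_1,t_2\in\Z_p$.
\end{enumerate}
\end{introcorollary}

\subsection{}
Several ingredients are borrowed. Gluing a tensor category from truncations is the method of \cite{EHS}, and its $p$-adic version for symmetric groups is indicated in \cite{H}. Recovering a highest weight category from an interpolated category of tilting modules is the theme of \cite{BS,FG}. Touz\'e \cite{T} evaluates strict polynomial functors, right exactly, on any object, and proves exactness for a class of target categories; Proposition \ref{prop:eval} adds a criterion in terms of the object. Lemma \ref{lem:trace} is a version for partial traces of a computation in \cite[Section 2]{EHO}. Splitting off free summands after base change goes back to Deligne \cite{D} and, in characteristic $p$, to Coulembier \cite{C1}, who characterized the objects that are locally free of finite rank. For vector spaces in characteristic zero, the complexes of Subsection \ref{ss:contr} are those studied in \cite{SSW}.

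\subsection{Structure of the paper}
Sections \ref{sec:not} and \ref{sec:prelim} fix notation and collect known facts. Koszul objects are studied in Section \ref{sec:koszul}. Section \ref{sec:D} defines an additive category $\cD_t$ of ``tilting modules for $GL_t$''. Section \ref{sec:comp} contains the main step, a comparison of the realizations of $\cD_t$ at different Koszul objects. The category $\cV_t$ is built in Section \ref{sec:V}. Theorem \ref{thm:A} and Corollary \ref{cor:C} are proved in Section \ref{sec:univ}, and Theorem \ref{thm:B} in Sections \ref{sec:frob} and \ref{sec:class}.

\section{Notation}\label{sec:not}

\subsection{Tensor categories}
We write SM for symmetric monoidal. A \emph{tensor category} is an essentially small $k$-linear abelian rigid SM category with $\End(\triv)=k$. It is \emph{pre-Tannakian} if its objects have finite length. From now on a \emph{tensor functor} is an exact $k$-linear SM functor between tensor categories; such a functor is faithful. In a tensor category $\cT$ the product $\otimes$ is exact and $\triv$ is simple. If $A$ is a nonzero commutative algebra in $\Ind\cT$, then $A\otimes-$ is exact and faithful.

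\subsection{Powers}
The invariants and the coinvariants of $\fS_n$ on $X^{\otimes n}$ are denoted $\Gamma^nX$ and $S^nX$. The object $\Lambda^nX$ is both a subobject and a quotient of $X^{\otimes n}$. This gives a comultiplication $\Lambda^{a+b}X\to\Lambda^aX\otimes\Lambda^bX$ and a multiplication in the opposite direction. The differential of \eqref{eq:koszul} is induced by $\Lambda^iX\subset\Lambda^{i-1}X\otimes X$ and by the product in $SX$. With $K_0=\triv$, we have
\begin{equation}\label{eq:kunneth}
K_n(X\oplus Y)\cong\bigoplus_{a+b=n}K_a(X)\otimes K_b(Y).
\end{equation}
For a finite sequence $\alpha$ of nonnegative integers we put $|\alpha|=\sum\alpha_i$ and $\Lambda^\alpha=\bigotimes_i\Lambda^{\alpha_i}$, and define $S^\alpha$ and $\Gamma^\alpha$ likewise.

\section{Preliminaries on polynomial functors and $GL_N$}\label{sec:prelim}

\subsection{Strict polynomial functors}
Let $\cP=\bigoplus_n\cP_n$ be the SM abelian category of strict polynomial functors, and let $I\in\cP_1$ be the identity functor. Let $\cE\subset\cP$ be the full SM subcategory on the objects $\Lambda^\alpha$. We use the following facts, see \cite{FS,G,Do} and \cite[Section 4]{BEEO}.
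\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\cP_n$ has finite global dimension. The $\Gamma^\alpha$ with $|\alpha|=n$ are projective generators and the $S^\alpha$ are injective cogenerators. If $M^\alpha$ is the permutation module, then $\Gamma^\alpha=\Hom_{\fS_n}(M^\alpha,I^{\otimes n})$ and $\Hom_\cP(\Gamma^\alpha,\Gamma^\beta)=\Hom_{\fS_n}(M^\beta,M^\alpha)$.
\item\label{P2} The simple functor $L_\lambda$ embeds in $S^\lambda$ and is a subquotient of $\Lambda^{\lambda'}$, where $\lambda'$ is the transposed partition. Evaluation at $k^N$ identifies the polynomial representations of $GL_N$ with the quotient of $\cP$ by the Serre subcategory generated by the $L_\lambda$ with more than $N$ rows. In particular it is fully faithful in degrees $\le N$.
\item\label{P3} $\Hom_\cP(\Lambda^\alpha,\Lambda^\beta)$ is spanned by the \emph{standard morphisms}
$$\bigotimes_i\Lambda^{\alpha_i}\to\bigotimes_{i,j}\Lambda^{m_{ij}}\to\bigotimes_j\Lambda^{\beta_j},$$
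which comultiply, permute and multiply. Here $(m_{ij})$ runs over the matrices with row sums $\alpha$ and column sums $\beta$.
\item\label{P4} $D^b(\cP_n)$ is equivalent to the bounded homotopy category of summands of direct sums of the $\Lambda^\alpha$ with $|\alpha|=n$.
\end{enumerate}

\subsection{A filtration on $\Rep(GL_N)$}\label{ss:GL}
Put $\|\mu\|=\sum|\mu_i|$ for $\mu\in\Z^N$. The dominant weights with $\|\mu\|\le d$ form a finite saturated set. Hence $\Rep^d(GL_N)$ is a highest weight category with finitely many simple objects $L(\mu)$. It is a Serre subcategory of $\Rep(GL_N)$ closed under duality. Its category $\Tilt^d(GL_N)$ of tilting objects consists of the summands of direct sums of the modules $\Lambda^\alpha V\otimes(\Lambda^\beta V)^*$ with $|\alpha|+|\beta|\le d$, where $V=k^N$. The natural functor
\begin{equation}\label{eq:tilt}
K^b(\Tilt^d(GL_N))\to D^b(\Rep^d(GL_N))
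\end{equation}
is an equivalence. For all this see \cite{Do,R} and \cite[II.A, II.E]{J}.

\section{Koszul objects}\label{sec:koszul}

Throughout this section $X$ is an object of a tensor category $\cT$.

\subsection{Evaluation of polynomial functors}

\begin{proposition}\label{prop:eval}
If $X$ is Koszul, there is an exact SM functor $\cP\to\cT$, $P\mapsto P(X)$, with $I(X)=X$.
\end{proposition}

Being exact and SM, this functor takes $\Gamma^n,S^n,\Lambda^n,I^{(j)}$ to $\Gamma^nX,S^nX,\Lambda^nX,X^{(j)}$. We write $f_X$ for the image of a morphism $f$.

\begin{proof}
By \ref{P1}, the rule $\Gamma^\alpha\mapsto\Hom_{\fS_n}(M^\alpha,X^{\otimes n})=\Gamma^\alpha X$ is an SM functor on projective generators. It extends to a right exact SM functor $P\mapsto P(X)$, as in \cite{T}. Call $P$ \emph{acyclic} if the higher left derived functors vanish on it. By the K\"unneth formula, a tensor product of acyclic objects is acyclic.

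We show by induction on $n$ that $\Lambda^n$ is acyclic and that $I^{\otimes n}\to\Lambda^n$ is sent to $X^{\otimes n}\to\Lambda^nX$. In $\cP$ there is a resolution
$$0\to\Gamma^n\to\Gamma^{n-1}\otimes\Lambda^1\to\dots\to\Gamma^1\otimes\Lambda^{n-1}\to\Lambda^n\to0.$$
The terms before $\Lambda^n$ are acyclic by induction. The differentials between them are induced by the inclusions $\Gamma^{n-i}\otimes I^{\otimes i}\subset\Gamma^{n-i-1}\otimes I^{\otimes i+1}$. So this part of the resolution is sent to the corresponding part of $K_n(X^*)^*$. The latter complex is exact and ends in $\Lambda^nX$, which proves the claim. The inclusion $\Lambda^n\subset I^{\otimes n}$ is sent to $\Lambda^nX\subset X^{\otimes n}$, because its composite with the projection is the antisymmetrizer.

Right exactness gives $S^n(X)=S^nX$. The resolution $K_n(I)$ of $S^n$ is therefore sent to $K_n(X)$, which is exact. By a second induction all $S^n$ are acyclic, and hence so are all injective objects of $\cP$. Every object has a finite injective resolution, so by dimension shifting every object is acyclic.
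\end{proof}

\subsection{Finite rank}

\begin{proposition}\label{prop:finite}
If $X$ is Koszul, $\Lambda^nX\ne0$ and $\Lambda^{n+1}X=0$, then some tensor functor $\Rep(GL_n)\to\cT$ takes $k^n$ to $X$.
\end{proposition}

\begin{proof}
We have $\Lambda^mX=0$ for all $m>n$. By \ref{P2}, evaluation at $X$ factors through an exact SM functor on polynomial representations of $GL_n$. It sends $\det$ to $L=\Lambda^nX$, so the symmetry of $L\otimes L$ is the identity. By duality, the identity of $L\otimes L^*$ then factors through $\triv$. As $L\neq0$, it is invertible. The functor therefore extends to $\Rep(GL_n)$, which is obtained from the polynomial representations by inverting $\det$.
\end{proof}

\subsection{Free summands}
Let $R_r(X)=S(X^{\oplus r}\oplus X^{*\oplus r})\in\Ind\cT$. For $1\le a,b\le r$ let $q_{ab}:\triv\to R_r(X)$ be the coevaluation into the product of the $a$-th copy of $X$ and the $b$-th copy of $X^*$.

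\begin{lemma}\label{lem:split}
Let $X$ be Koszul with $\Lambda^rX^{(j)}\ne0$ for all $j$. Then there is a nonzero commutative algebra $A\in\Ind\cT$ such that $A\otimes X\cong A^{\oplus r}\oplus X'$ as $A$-modules.
\end{lemma}

\begin{proof}
Put $R=R_r(X)$ and $D=\det(q_{ab})$. The tautological maps $R^{\oplus r}\to R\otimes X\to R^{\oplus r}$ compose to the matrix $(q_{ab})$. So $A=R[D^{-1}]$ will do, provided $D$ is not nilpotent.

By duality $D^m$ is a morphism $\Gamma^{rm}(X^{\oplus r})\to S^{rm}(X^{\oplus r})$. Each monomial in the $q_{ab}$ is built from inclusions, permutations and projections. So $D^m$ is the value at $X$ of a morphism $\delta_m$ of $\cP$ which does not depend on $X$. On a vector space $U$ with a basis, the Cauchy--Binet formula gives $D=\sum_Jx_Jy_J$, where $x_J$ and $y_J$ are the maximal minors of two generic matrices. For $m=p^j$ we get $D^m=\sum_Jx_J^my_J^m$. The image of $\delta_m$ on $U$ is thus the span of the $x_J^m$, which is $\Lambda^r(U^{(j)})$. By Proposition \ref{prop:eval} the image of $(\delta_m)_X$ is $\Lambda^rX^{(j)}\ne0$.
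\end{proof}

\subsection{The complex of contractions}\label{ss:contr}
Fix $d\ge1$. Let $C(X)=R_d(X)\otimes\bigwedge(\theta_{ab})$, with $\partial\theta_{ab}=q_{ab}$, be the Koszul complex of the $d^2$ elements $q_{ab}$. It is graded by $\N^d\times\N^d$. The component $C_{\alpha,\beta}(X)$ is a bounded complex in $\cT$ with $S^\alpha X\otimes S^\beta(X^*)$ in degree $0$. Its other terms are direct sums of objects $S^{\alpha'}X\otimes S^{\beta'}(X^*)$ with $|\alpha'|+|\beta'|<|\alpha|+|\beta|$. Put $Q_{\alpha,\beta}(X)=H_0(C_{\alpha,\beta}(X))$.

\begin{lemma}\label{lem:regular}
If $X$ is Koszul and $\Lambda^{d^2}X^{(j)}\ne0$ for all $j$, then $C_{\alpha,\beta}(X)$ is a resolution of $Q_{\alpha,\beta}(X)$.
\end{lemma}

\begin{proof}
Take $A$ from Lemma \ref{lem:split} with $r=d^2$, and index the free summands by pairs $s=(s_1,s_2)\in\{1,\dots,d\}^2$. Then
$$A\otimes R_d(X)=k[x_{s,a},y_{s,b}]\otimes R',\qquad q_{ab}=\sum_sx_{s,a}y_{s,b}+q'_{ab}.$$
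Here $R'$ is the symmetric algebra over $A$ on $d$ copies of $X'$ and $d$ copies of its dual, and $q'_{ab}\in\Hom(\triv,R')$.

Give weight $1$ to the variables $x_{s,s_1}$ and $y_{s,s_2}$, weight $0$ to the other variables and to $R'$, and weight $2$ to $\theta_{ab}$. The only term of weight $2$ in $q_{ab}$ is $x_{(a,b),a}\,y_{(a,b),b}$, and the others have smaller weight. So weight filters $A\otimes C(X)$, and the filtration is finite in each multidegree. The associated graded complex is the tensor product over $k$ of $R'$ with the Koszul complex of $d^2$ monomials in pairwise disjoint sets of variables. It has no higher homology. Hence neither has $A\otimes C(X)$, and neither has $C(X)$.
\end{proof}

\section{The category $\cD_t$}\label{sec:D}

\subsection{Partial traces}

\begin{lemma}\label{lem:trace}
For every $f:E\otimes\Lambda^c\to E'\otimes\Lambda^c$ in $\cE$ there are $f_0,\dots,f_c:E\to E'$ in $\cE$ with the following property. For every Koszul object $X$ of any tensor category, the partial trace of $f_X$ over $\Lambda^cX$ equals
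$$\sum_{j=0}^c\dim(\Lambda^jX)\,(f_j)_X.$$
\end{lemma}

\begin{proof}
We use induction on $c$. By \ref{P3} we may assume that $f$ is standard. Let $e$ be the entry of its matrix in the last row and the last column. By associativity and coassociativity,
$$f=(v\otimes\mu)\circ(1\otimes\sigma\otimes1)\circ(u\otimes\Delta).$$
Here $u:E\to E''\otimes\Lambda^{c-e}$ and $v:E''\otimes\Lambda^{c-e}\to E'$ are morphisms of $\cE$, the maps $\Delta:\Lambda^c\to\Lambda^{c-e}\otimes\Lambda^e$ and $\mu:\Lambda^{c-e}\otimes\Lambda^e\to\Lambda^c$ are the comultiplication and the multiplication, and $\sigma$ exchanges the two factors $\Lambda^{c-e}$.

Slide $\mu$ around the trace, and use that the partial trace of a symmetry is the identity. The partial trace of $f_X$ becomes $v_X\circ(1\otimes\tau)\circ u_X$, where $\tau\in\End(\Lambda^{c-e}X)$ is the partial trace of $(\Delta\mu)_X$ over $\Lambda^eX$. If $e=c$, then $\tau=\dim\Lambda^cX$. If $e<c$, the induction hypothesis applies to $\Delta\mu$.
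\end{proof}

\subsection{Definition of $\cD_t$}
Fix $t\in\Z_p$. In the notation of Lemma \ref{lem:trace} put $\Tr_t(f)=\sum_j\binom tjf_j$, and define the trace over $\Lambda^\gamma$ by iteration. Thus $\Tr_t(f)_X$ is the partial trace of $f_X$ over $\Lambda^\gamma X$ whenever $X$ is Koszul and $\dim\Lambda^jX=\binom tj$ for $j\le|\gamma|$.

By Lucas' theorem this applies to $X=k^N$ if $N\equiv t\pmod{p^m}$ and $p^m>|\gamma|$. For large $N$, evaluation at $k^N$ is faithful in any given degree. Hence $\Tr_t$ does not depend on any choices. For the same reason it satisfies the axioms of a trace on an SM category, since each instance of an axiom involves finitely many morphisms.

Joyal, Street and Verity \cite{JSV} associate a rigid SM category to a traced SM category. In our case its objects are pairs $[\alpha,\beta]$, and
$$\Hom([\alpha,\beta],[\alpha',\beta'])=\Hom_\cP(\Lambda^\alpha\otimes\Lambda^{\beta'},\Lambda^{\alpha'}\otimes\Lambda^\beta).$$
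Composition through $[\alpha',\beta']$ is computed by a trace over $\Lambda^{\beta'}$. The tensor product is concatenation and $[\alpha,\beta]^*=[\beta,\alpha]$; neither operation involves traces. Let $\cD_t$ be the additive Karoubi envelope of this category. Let $\cD_t^d$ consist of the summands of direct sums of the $[\alpha,\beta]$ with $|\alpha|+|\beta|\le d$.

\subsection{Realizations}

\begin{definition}
Let $d\geq1$. A Koszul object $X$ is a \emph{$d$-approximation of $t$} if $\dim\Lambda^nX=\binom tn$ for $n\le d$, and $\Lambda^{2d^2}X^{(j)}\ne0$ for all $j$.
\end{definition}

A $d'$-approximation is a $d$-approximation for $d\le d'$. The space $k^N$ is a $d$-approximation if $N\ge2d^2$ and $N\equiv t\pmod{p^m}$ with $p^m>d$.

A $d$-approximation $X\in\cT$ defines a $k$-linear functor
$$F_X:\cD_t^d\to\cT,\qquad[\alpha,\beta]\mapsto\Lambda^\alpha X\otimes(\Lambda^\beta X)^*,$$
which takes $f$ to the morphism adjoint to $f_X$. It respects composition by the defining property of $\Tr_t$. It commutes with duality, and with tensor products as long as they stay in $\cD_t^d$. If $V=k^N$ is a $d$-approximation, then $N\ge2d$. So by \ref{P2} and Subsection \ref{ss:GL},
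\begin{equation}\label{eq:DTilt}
F_V:\cD_t^d\xrightarrow{\ \sim\ }\Tilt^d(GL_N).
\end{equation}

\section{Comparison of realizations}\label{sec:comp}

\subsection{}
The purpose of this section is the following result.

\begin{theorem}\label{thm:comp}
Let $V=k^N$ and $X\in\cT$ be $d$-approximations of $t$, and let $C\in K^b(\cD_t^d)$. If the cohomology of $F_V(C)$ is concentrated in degree $0$, then so is that of $F_X(C)$.
\end{theorem}

\begin{proof}
By \eqref{eq:tilt} and \eqref{eq:DTilt}, $F_X$ induces a triangulated functor
$$\Phi:D^b(\Rep^d(GL_N))\simeq K^b(\cD_t^d)\to D^b(\cT),$$
which commutes with duality. Call a module $M\in\Rep^d(GL_N)$ \emph{good} if $\Phi(M)$ has cohomology only in degree $0$, and put $\phi=H^0\Phi$. We must show that all modules are good.

\textbf{Step 1.} \emph{Let $P\in\cP_a$ and $P'\in\cP_b$ with $a+b\le d$. Then $P(V)\otimes P'(V)^*$ is good, and $\phi$ takes it to $P(X)\otimes P'(X)^*$, naturally in $P$ and $P'$.}

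Represent $P$ and $P'$ by complexes $P^\bullet$ and $P'^\bullet$ as in \ref{P4}. The module is then represented by the complex $P^\bullet\otimes(P'^\bullet)^*$ over $\cD^d_t$. Its image under $F_X$ is $P^\bullet(X)\otimes P'^\bullet(X)^*$, and Proposition \ref{prop:eval} applies. Naturality holds because morphisms lift to chain maps.

\textbf{Step 2.} \emph{The modules $Q_{\alpha,\beta}(V)$ with $|\alpha|+|\beta|\le d$ are good.}

Since $S^\beta(V^*)=(\Gamma^\beta V)^*$, the terms of $C_{\alpha,\beta}(V)$ are good by Step 1, and $\phi$ takes them to the terms of $C_{\alpha,\beta}(X)$. By naturality, $\phi$ takes the projection from a mixed tensor power of $V$ onto $S^{\alpha'}V\otimes S^{\beta'}(V^*)$ to the same projection for $X$. Multiplication by $q_{ab}$ is covered by the map of mixed tensor powers which inserts a coevaluation, and this map comes from $\cD_t^d$. Hence $\phi(C_{\alpha,\beta}(V))\cong C_{\alpha,\beta}(X)$ as complexes.

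By Lemma \ref{lem:regular} both complexes are resolutions. Now if $M'\subset M$ are good and $\phi(M')\to\phi(M)$ is injective, then $M/M'$ is good and $\phi(M/M')$ is the cokernel. Applying this repeatedly, from the left end of $C_{\alpha,\beta}(V)$, proves Step 2.

\textbf{Step 3.} \emph{Every simple object of $\Rep^d(GL_N)$ embeds in a module from Step 2.}

This is Lemma \ref{lem:socle} below.

\textbf{Step 4.} There are finitely many simple objects. So there is a least integer $c$ such that $H^c\Phi$ is nonzero on $\Rep^d(GL_N)$, and $H^c\Phi(L)\ne0$ for some simple $L$. Embed $L$ in a good module $Q$, and consider the exact sequence
$$H^{c-1}\Phi(Q/L)\to H^c\Phi(L)\to H^c\Phi(Q).$$
The left term vanishes by the choice of $c$. Hence the right term does not, and $c=0$. Thus no $\Phi(M)$ has negative cohomology. Since $\Phi(M^*)\cong\Phi(M)^*$, none has positive cohomology.
\end{proof}

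\subsection{The socle of $Q_{\alpha,\beta}(V)$}
As $N\ge2d$, a dominant weight with $\|\lambda\|\le d$ has the form $\lambda=(\alpha_1,\dots,\alpha_d,0,\dots,0,-\beta_d,\dots,-\beta_1)$ for partitions $\alpha$ and $\beta$.

\begin{lemma}\label{lem:socle}
The module $L(\lambda)$ embeds in $Q_{\alpha,\beta}(V)$.
\end{lemma}

\begin{proof}
The sum of all $Q_{\alpha,\beta}(V)$ is the coordinate ring of the scheme $Z$ of tuples $(\xi_1,\dots,\xi_d;v_1,\dots,v_d)\in(V^*)^d\times V^d$ with $\xi_a(v_b)=0$. By Lemma \ref{lem:regular}, $Z$ is a complete intersection of dimension $2dN-d^2$.

The open subscheme where the $\xi_a$ are independent is a vector bundle over an open subset of $(V^*)^d$. For $j>0$, the locus where they have rank $d-j$ has dimension
$$dN-j(N-d+j)+d(N-d+j)=\dim Z-j(N-2d+j)<\dim Z.$$
So $Z$ is irreducible and generically reduced. Being Cohen--Macaulay, it is integral. The points where the $\xi_a$ are independent and the $v_b$ are independent form a single $GL_N$-orbit. This orbit is dense and contains $z=(e_1^*,\dots,e_d^*;e_N,\dots,e_{N-d+1})$.

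It follows that evaluation at $z$ is nonzero on every nonzero submodule of $Q_{\alpha,\beta}(V)$. This functional vanishes on all weight spaces except the one of weight $\lambda$. So every nonzero submodule has $\lambda$ as a weight.

By \ref{P2}, $L_\alpha(V)\otimes L_\beta(V^*)$ is a submodule of $S^\alpha V\otimes S^\beta(V^*)$. It has $\lambda$ as a weight, and all its weights are $\le\lambda$. Its image in $Q_{\alpha,\beta}(V)$ is nonzero, because the weights of the kernel of the projection have norm less than $\|\lambda\|$. A simple submodule of this image has highest weight $\lambda$.
\end{proof}

\section{The category $\cV_t$}\label{sec:V}

\subsection{Construction}
Choose a $d$-approximation $V=k^N$. Let $\cV_t^d\subset K^b(\cD_t^d)$ be the full subcategory of complexes $C$ such that $F_V(C)$ has cohomology only in degree $0$. By Theorem \ref{thm:comp}, applied with $X=k^{N'}$ and then with the roles exchanged, $\cV^d_t$ does not depend on $N$. By \eqref{eq:tilt} and \eqref{eq:DTilt} we have equivalences
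\begin{equation}\label{eq:E}
E_N=H^0F_V:\cV_t^d\xrightarrow{\ \sim\ }\Rep^d(GL_N).
\end{equation}
Short exact sequences in $\cV^d_t$ come from distinguished triangles in $K^b(\cD_t^d)$.

For $d\le d'$ we may use the same $N$ for both indices. So $\cV_t^d$ is a Serre subcategory of $\cV_t^{d'}$. We define
$$\cV_t=\bigcup_d\cV_t^d\subset K^b(\cD_t),\qquad V_t=[(1),\emptyset].$$

\subsection{Properties}

\begin{proposition}\label{prop:V}
\begin{enumerate}[label=(\alph*)]
\item $\cV_t$ is a pre-Tannakian category containing $\cD_t$. The equivalences $E_N$ are SM as long as the products stay in $\cV^d_t$.
\item $\cV_t^d$ is a highest weight category whose tilting objects form $\cD^d_t$. Each of its objects is a subquotient of an object of $\cD_t^d$, and of a direct sum of mixed tensor powers of $V_t$.
\item $\Lambda^nV_t=[(n),\emptyset]$. The object $V_t$ is Koszul of infinite rank, and $\dim\Lambda^nV_t=\binom tn$.
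\end{enumerate}
\end{proposition}

\begin{proof}
The category $K^b(\cD_t)$ is rigid SM with $\End(\triv)=k$. Take $N$ to be a $(d+d')$-approximation. The K\"unneth formula then shows that $\cV_t^d\otimes\cV_t^{d'}\subset\cV_t^{d+d'}$, and that $E_N$ respects this product and its symmetry. Clearly $\cV_t^d$ is closed under duality. This proves (a). Part (b) follows from \eqref{eq:E} and \eqref{eq:tilt}. Each assertion in (c) takes place in some $\cV_t^d$, and is transported there from $\Rep^d(GL_N)$ for a large $N$.
\end{proof}

\section{Universal property}\label{sec:univ}

\subsection{Proof of Theorem \ref{thm:A}}
Tensor functors are exact and faithful. So by Proposition \ref{prop:V}(c) they take $V_t$ to objects of the required kind.

\emph{Essential surjectivity.} An object $X$ as in the theorem is a $d$-approximation for every $d$. It therefore gives SM functors $F_X:\cD_t\to\cT$ and $K^b(\cD_t)\to D^b(\cT)$. By Theorem \ref{thm:comp}, the second one takes $\cV_t$ into $\cT$. The resulting functor $H^0F_X:\cV_t\to\cT$ is SM by the K\"unneth formula. It is exact because short exact sequences come from triangles, and it takes $V_t$ to $X$.

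\emph{Full faithfulness.} Let $U,U':\cV_t\to\cT$ be tensor functors and let $\theta:U(V_t)\to U'(V_t)$ be an isomorphism. A monoidal extension of $\theta$ is determined on mixed tensor powers. Since $U$ and $U'$ are exact, it is determined on their subquotients. So there is at most one extension.

To construct it, note that $\theta^{\otimes n}$ commutes with $\fS_n$. It induces isomorphisms $U(\Lambda^nV_t)\to U'(\Lambda^nV_t)$ compatible with multiplication and comultiplication. On the duals we take the inverse transposes. Every morphism between objects $[\alpha,\beta]$ is built from morphisms of $\cE$, evaluations and coevaluations. By \ref{P3} we obtain a monoidal isomorphism $U|_{\cD_t}\cong U'|_{\cD_t}$.

An object $C\in\cV_t^d$ is a complex $C^\bullet$ of objects of $\cD_t^d\subset\cV_t^d$. The equivalence $E_N$ shows that $C\cong H^0(C^\bullet)$ in the abelian category $\cV_t^d$, naturally in $C$. Hence
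$$U(C)\cong H^0(UC^\bullet)\cong H^0(U'C^\bullet)\cong U'(C).$$
This extends our isomorphism to $\cV_t^d$. By Proposition \ref{prop:V}(b) such an extension is unique, so the extensions for different $d$ agree. Finally, monoidality is an equality of two natural transformations between biexact functors. It holds on $\cD_t\times\cD_t$, hence on subquotients, hence everywhere. \qed

\begin{remark}\label{rem:example}
Let $p$ be odd and let $\Pi$ be the odd line. Then $\Lambda^n\Pi=\Pi^{\otimes n}$ for $n<p$, $\Lambda^n\Pi=0$ for $n\geq p$, and $S^2\Pi=0$. So $\sum_n\dim(\Lambda^n\Pi)z^n=(1+z)^{p-1}$, and $K_p(\Pi)$ has a single nonzero term. The object $X=V_{t-p+1}\oplus\Pi$ of $\cV_{t-p+1}\boxtimes\mathrm{sVec}$ thus has infinite rank and satisfies $\dim\Lambda^nX=\binom tn$. By \eqref{eq:kunneth} it is not Koszul, so it does not come from $\cV_t$.
\end{remark}

\subsection{The envelope of an object}\label{ss:env}
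Let $\cF$ be the free additive $k$-linear rigid SM category on one object. By \cite[Theorem 5.1, Propositions 3.5 and 4.4]{BK} there is an SM functor from $\cF$ to a rigid abelian SM category $T(\cF)$ with the following properties.
\begin{itemize}
\item Additive SM functors from $\cF$ to a rigid abelian SM category are equivalent to exact SM functors from $T(\cF)$.
\item Every object of $T(\cF)$ is a subquotient of an object coming from $\cF$.
\item The quotient of $T(\cF)$ by a Serre tensor ideal is rigid abelian SM.
\end{itemize}

An object $X$ of a tensor category $\cT$ thus defines an exact SM functor $T(\cF)\to\cT$. Let $\cN(X)$ be its kernel and put $\cU(X)=T(\cF)/\cN(X)$. This category has a faithful exact functor to $\cT$. So it is a tensor category, and it is pre-Tannakian if $\cT$ is. It plays the role of the local abelian envelope of \cite{C3}. Since tensor functors are faithful, we have:
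\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} $\cN(GX)=\cN(X)$ for every tensor functor $G$.
\item\label{U2} The groupoid of tensor functors $\cU(X)\to\cT'$ is equivalent to the groupoid of objects $Y\in\cT'$ with $\cN(Y)=\cN(X)$.
\end{enumerate}

Now let $\cT$ be pre-Tannakian, with fundamental group $\pi(\cT)$. For an affine group scheme $G$ in $\cT$ and a homomorphism $\epsilon:\pi(\cT)\to G$, the category $\Rep_\cT(G,\epsilon)$ consists of the representations of $G$ in $\cT$ on which $\epsilon$ induces the canonical action of $\pi(\cT)$. For $G=GL(X)$, the map $\epsilon$ is the canonical action on $X$. Deligne's theorem \cite[8.17]{D} states that a tensor functor $F:\cU\to\cT$ of pre-Tannakian categories induces an equivalence $\cU\simeq\Rep_\cT(\underline{\operatorname{Aut}}^\otimes(F),\epsilon)$. We apply it as in the last section of \cite{EHS}.

\begin{lemma}\label{lem:env}
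If $\cT$ is pre-Tannakian, the functor $F:\cU(X)\to\cT$ induces an equivalence $\cU(X)\simeq\Rep_\cT(GL(X),\epsilon)$.
\end{lemma}

\begin{proof}
It suffices to show that $\underline{\operatorname{Aut}}^\otimes(F)\to GL(X)$ is an isomorphism. It is injective on points, because every object of $\cU(X)$ is a subquotient of a direct sum of mixed tensor powers. By \ref{U1} and \ref{U2}, $F$ lifts to $\Rep_\cT(GL(X),\epsilon)$, with the generator going to the tautological representation. So $GL(X)$ acts on $F$, which provides a section.
\end{proof}

\subsection{Proof of Corollary \ref{cor:C}}
(a) For each $d$, the space $k^N$ is a $d$-approximation for $\fU$-almost all $N$. The functors $E_N$ therefore define an exact SM functor $\cV_t\to\prod_\fU\Rep(GL_N)$. Write $\cV_t^d$ as the category of finite-dimensional modules over a finite-dimensional algebra $B$, and let $\mathbb K$ be the ultrapower of $k$. By \eqref{eq:E}, the objects of bounded length in $\prod_\fU\Rep^d(GL_N)$ form the category of finite-dimensional $\mathbb K\otimes B$-modules. As $d$ varies, these are exactly the subquotients of finite direct sums of mixed tensor powers of $(k^N)_N$.

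(b) The generator of $\cU(X)$ satisfies the hypotheses of Theorem \ref{thm:A}, since its image in $\cT$ does. This gives a tensor functor $\cV_t\to\cU(X)$. Then $\cN(V_t)=\cN(X)$, which gives a tensor functor in the other direction. They are mutually inverse by Theorem \ref{thm:A} and \ref{U2}. Now apply Lemma \ref{lem:env}. The object $V_{t_1}\oplus V_{t_2}$ satisfies the hypotheses with $t=t_1+t_2$, by \eqref{eq:kunneth} and Proposition \ref{prop:V}(c). \qed

\section{Frobenius exact categories}\label{sec:frob}

\subsection{Frobenius functors: reminder}\label{ss:frob}
The facts in this subsection are from \cite[Section 3]{CEO}. Let $\Ver_p$ and $\Ver_p^{\en}$ be the semisimplifications of $\Rep(C_p)$ and $\Rep(\fS_p)$. For a pre-Tannakian category $\cT$, semisimplifying the action on $X^{\otimes p}$ gives additive SM functors
$$\Fr:\cT\to\cT\boxtimes\Ver_p,\qquad\Fr^{\en}:\cT\to\cT\boxtimes\Ver_p^{\en}.$$
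The first is obtained from the second by restriction to $C_p$, and both commute with tensor functors. They become $k$-linear once the scalars of the target are twisted by the Frobenius of $k$. We make this twist silently, as none of the conditions below depends on it.

The coefficients of simple objects in $\Fr(X)$ and $\Fr^{\en}(X)$ are subquotients of $X^{\otimes p}$. Let $\omega:\cT\to\Vect$ be $k$-linear, faithful and exact. Then $\omega$ takes the coefficients of $\Fr^{\en}(X)$ to the multiplicity spaces of the non-projective indecomposable $\fS_p$-modules in $\omega(X^{\otimes p})$. For the trivial character, and for the sign if $p>2$, the coefficient is the image of the map from $\chi$-invariants to $\chi$-coinvariants of $X^{\otimes p}$. We denote these two coefficients by $X_+$ and $X_-$. For $p=2$ we put $X_-=0$.

For $p>2$, the $L_i$ with $i$ odd span a tensor subcategory $\Ver_p^+$ of $\Ver_p$, which also embeds in $\Ver_p^{\en}$. The object $L_{p-1}$ is the odd line, and $L_{p-1}\otimes L_i=L_{p-i}$. Let $\bar S\in\Ver_p^{\en}$ be the image of the sign. By \cite[Example 3.3]{CEO},
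\begin{equation}\label{eq:FrL}
\Fr^{\en}(L_i)=\begin{cases}\triv\boxtimes L_i,&i\text{ odd},\\ L_{p-1}\boxtimes(L_{p-i}\otimes\bar S),&i\text{ even}.\end{cases}
\end{equation}

Define full subcategories $\cT_0\subset\cT_1\subset\cT_2\subset\cT$ by requiring that $\Fr^{\en}(X)$ involve, respectively, only $\triv$; only $\triv$ and $\bar S$; only $L_i$ and $L_i\otimes\bar S$ with $i$ odd. The objects of $\cT_2$ are those \emph{of Verlinde type}. For $p=2$ we have $\Ver^{\en}_2=\Vect$, and all three subcategories equal $\cT$. A Frobenius exact category of moderate growth has a tensor functor to $\Ver_p$ \cite[Theorem 1.1]{CEO}, so in that case $\cT_2=\cT$.

For the rest of this section $\cT$ is Frobenius exact. By \cite[Proposition 3.4]{CEO}, this is equivalent to the exactness of any one of $\Fr$, $\Fr^{\en}$ and $X\mapsto X_+$. It is also equivalent to the existence of a faithful exact $k$-linear SM functor
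$$\Sigma:\cT\to\cM$$
to an abelian SM category which takes every short exact sequence to a split one. We fix such a $\Sigma$. The $\cT_i$ are then closed under subquotients, tensor products and duals. Moreover $Y\mapsto Y_+$ is a tensor endofunctor of $\cT_0$, and $\Fr(Y)=Y_+\oplus Y_-$ is a tensor endofunctor of $\cT_1$.

\subsection{Tensor powers}
Let $H\subset\fS_n$ be a subgroup. For $Q\subset H$ and a $Q$-equivariant morphism $f$ between objects with $H$-action, the transfer is $\tr_Q^H(f)=\sum_{h\in H/Q}hfh^{-1}$. Call an $H$-equivariant morphism \emph{intransitive} if it is a sum of transfers from subgroups that are not transitive on $\{1,\dots,n\}$.

Intransitive morphisms form an ideal, which is stable under transfer and, by Mackey's formula, under restriction. The identity of an object induced from an intransitive subgroup is intransitive. If $H$ is a transitive $p$-group, its intransitive subgroups have index divisible by $p$. In that case an intransitive morphism induces the zero map from invariants to coinvariants.

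\begin{lemma}\label{lem:wreath}
Let $Y\in\cT_1$ and $m\ge1$. As an object with an action of $\fS_p\wr\fS_m\subset\fS_{pm}$,
$$\Sigma Y^{\otimes pm}\cong(\Sigma Y_+)^{\otimes m}\oplus(\Sigma Y_-\otimes\sgn)^{\otimes m}\oplus U_m,$$
where the identity of $U_m$ is intransitive.
\end{lemma}

\begin{proof}
First let $m=1$. After applying $\Sigma$, choose sections of the surjections from the $\chi$-invariants onto $Y_\pm$, and retractions of the inclusions of $Y_\pm$ in the $\chi$-coinvariants. They exhibit $\Sigma Y_+\oplus(\Sigma Y_-\otimes\sgn)$ as an equivariant summand of $\Sigma Y^{\otimes p}$. Let $U=U_1$ be the complement.

Let $x=1-\sigma$ for a generator $\sigma$ of $C_p$, and write $\widehat H=\ker x^{p-1}/\im x$. The module $\omega(Y^{\otimes p})$ is a sum of trivial, sign and projective modules. Checking on each of these, we see that the sum of the $\chi$-invariants maps onto $\widehat H(Y^{\otimes p})$, with the same kernel as its map onto $Y_+\oplus Y_-$. Hence $\widehat H(U)=0$.

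The subobject $\ker x^{p-1}$ of $\Sigma Y^{\otimes p}$ is a summand, since it comes from $\cT$. So $\ker(x^{p-1}|_U)=xU$ has a complement $U'$ in $U$. The map $kC_p\otimes U'\to U$ is surjective because $x$ is nilpotent. It is injective on $\ker x=x^{p-1}\otimes U'$, hence injective. Thus $U$ is induced from the trivial subgroup of $C_p$. As $[\fS_p:C_p]$ is prime to $p$, the object $U$ is a summand of $\Ind_1^{\fS_p}U$.

For general $m$, expand the $m$-th tensor power of this decomposition. The mixed terms are induced from subgroups $\fS_p\wr(\fS_a\times\fS_b\times\fS_c)$ with $a,b,c<m$. The term $U^{\otimes m}$ is a summand of $(\Ind_1^{\fS_p}U)^{\otimes m}$, which is induced from the top group $\fS_m$. All these subgroups are intransitive.
\end{proof}

\subsection{Objects of $\cT_0$}

\begin{theorem}\label{thm:T0}
Every $Y\in\cT_0$ is Koszul. If $\Lambda^rY\ne0$, then $\Lambda^rY^{(j)}\ne0$ for all $j$.
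\end{theorem}

Put $Y_0=Y$ and $Y_{j}=(Y_{j-1})_+$, with trivial group actions. The comparison of $Y_j$ with $Y^{(j)}$ is a theme of \cite[Section 5]{CEO}. We need it in the following form.

\begin{lemma}\label{lem:retract}
For $Y\in\cT_0$ and $n=p^j$ there are $\fS_n$-equivariant morphisms $\iota:\Sigma Y_j\to\Sigma Y^{\otimes n}$ and $\pi:\Sigma Y^{\otimes n}\to\Sigma Y_j$ such that $\pi\iota=\id$ and $\id-\iota\pi$ is intransitive.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $H=\fS_p\wr\fS_{n/p}$. Lemma \ref{lem:wreath} and the induction hypothesis for $Y_1$ give $H$-equivariant morphisms $\iota_0,\pi_0$ with the required properties over $H$. Put $\iota=\tr_H^{\fS_n}\iota_0$ and $\pi=\tr_H^{\fS_n}\pi_0$.

Let $P\subset H$ be a Sylow $p$-subgroup of $\fS_n$. It is transitive, and contains a $p$-cycle on each block of $H$. If a $p$-cycle preserves a partition into blocks of size $p$, its support is one of the blocks. So $P$ has just one fixed point on $\fS_n/H$.

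By Mackey's formula, $\iota-\iota_0$ is then a sum of transfers to $P$ from proper subgroups. As $P$ acts trivially on $\Sigma Y_j$, we get $\pi_0(\iota-\iota_0)=0$. Therefore $\iota-\iota_0=(\id-\iota_0\pi_0)\iota$ is intransitive over $P$. In the same way, so is $\pi-\pi_0$.

It follows that $\id-\pi\iota$ and $\id-\iota\pi$ are intransitive over $P$. The first is an endomorphism of an object with trivial action, so it is zero. The second equals $[\fS_n:P]^{-1}$ times its own transfer from $P$, so it is intransitive over $\fS_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T0}]
Let $M$ be an object with an $\fS_n$-action in an abelian category. Let $K(M)$ be the complex whose $i$-th term is the $\fS_{n-i}$-coinvariants of the image of the antisymmetrizer on the first $i$ letters. The functor $K$ is additive and commutes with exact functors, and $K(Y^{\otimes n})=K_n(Y)$.

We prove that $K_n(Y)$ is exact by induction on $n\geq 1$. If the action on $M$ is trivial, then $K(M)$ is the exact complex $M\xrightarrow{\id}M$. If $M$ is $Y^{\otimes n}$ restricted to $\fS_a\times\fS_b$ and induced back, with $a,b>0$, then $M$ is the part of bidegree $(a,b)$ in $(Y\oplus Y)^{\otimes n}$. So $K(M)=K_a(Y)\otimes K_b(Y)$ by \eqref{eq:kunneth}, and this is exact by induction. An intransitive endomorphism of $\Sigma Y^{\otimes n}$ is a sum of morphisms factoring through such objects $\Sigma M$. Hence it acts by zero on the homology of $\Sigma K_n(Y)$.

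If $n$ is not a power of $p$, a Sylow $p$-subgroup of $\fS_n$ is intransitive, and so the identity is intransitive. If $n=p^j$, then by Lemma \ref{lem:retract} the identity is the sum of an intransitive morphism and a morphism factoring through an object with trivial action. In both cases the homology vanishes. Since $Y^*\in\cT_0$ as well, $Y$ is Koszul.

The equality $\pi\iota=\id$ shows that $\Sigma Y_j$ is a summand of $\Sigma Y^{(j)}$. So $\Sigma\Lambda^rY_j$ is a summand of $\Sigma\Lambda^rY^{(j)}$. Finally $\Lambda^rY_j=(\Lambda^rY)_j$ is nonzero if $\Lambda^rY$ is, because $(-)_+$ is a tensor functor on $\cT_0$.
\end{proof}

By \cite[Theorem 2.3]{EHO} there is a unique $t\in\Z_p$ with $\sum_n\dim(S^nY)z^n=(1-z)^{-t}$. For $Y\in\cT_0$, exactness of the $K_n(Y)$ gives $\dim\Lambda^nY=\binom tn$. Define $\tau(Y)\in\T$ to be $[n]$ if $\Lambda^nY\ne0=\Lambda^{n+1}Y$, and to be $t$ if no exterior power vanishes. Theorem \ref{thm:T0}, Proposition \ref{prop:finite} and Theorem \ref{thm:A} now give the following.

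\begin{proposition}\label{prop:T0}
For every $Y\in\cT_0$ there is a tensor functor $\cV_{\tau(Y)}\to\cT$ taking $V_{\tau(Y)}$ to $Y$. \qed
\end{proposition}

\subsection{Objects of $\cT_1$ and $\cT_2$}
In this subsection $p$ is odd.

\begin{lemma}\label{lem:T1}
If $Y\in\cT_1$, then $(Y_+)_-=(Y_-)_+=0$.
\end{lemma}

\begin{proof}
Identify $\{1,\dots,p^2\}$ with $\F_p^2$. Let $H=\fS_p\wr\fS_p$ be the stabilizer of the partition into the lines $y=\mathrm{const}$. Applying Lemma \ref{lem:wreath} to $Y$ and then to $Y_\pm$, we get
$$\Sigma Y^{\otimes p^2}\cong\bigoplus_{\varepsilon,\eta=\pm}\Sigma(Y_\varepsilon)_\eta\otimes\chi_{\varepsilon\eta}\ \oplus\ U,$$
where $\id_U$ is intransitive. The character $\chi_{\varepsilon\eta}$ of $H$ has value $\varepsilon$ on a transposition inside a block, and value $\eta$ on a transposition of the top group.

Let $B$ be the image of the map from invariants to coinvariants of $\Sigma Y^{\otimes p^2}$ under the group of translations of $\F_p^2$. This is a transitive $p$-subgroup of $H$, so $B=\bigoplus\Sigma(Y_\varepsilon)_\eta$. The group $GL_2(\F_p)$ normalizes the translations, and so acts on $B$. Its elements lying in $H$ act through the characters $\chi_{\varepsilon\eta}$.

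The transvection $(x,y)\mapsto(x+y,y)$ lies in $H$ and has order $p$, so it acts trivially. Its conjugates generate $SL_2(\F_p)$, which therefore acts trivially too. Let $\zeta$ generate $\F_p^\times$. The maps $(x,y)\mapsto(\zeta x,y)$ and $(x,y)\mapsto(x,\zeta y)$ have equal determinants, so they act on $B$ in the same way. On $\Sigma(Y_\varepsilon)_\eta$ they act by $\varepsilon^p=\varepsilon$ and by $\eta$ respectively. Hence this summand is zero if $\varepsilon\ne\eta$.
\end{proof}

\begin{lemma}\label{lem:T2}
If $X\in\cT_2$, then $\Fr(X)=\bigoplus_{i\text{ odd}}X_i\boxtimes L_i$ with $X_i\in\cT_1$.
\end{lemma}

\begin{proof}
Restriction to $C_p$ takes both $L_i$ and $L_i\otimes\bar S$ to $L_i$. So $\Fr$ is a tensor functor $\cT_2\to\cT_2\boxtimes\Ver_p^+$, and $\Fr(X)$ has the stated form with $X_i\in\cT_2$. Frobenius functors commute with this tensor functor, as with any other. In $\cT\boxtimes\Ver_p^+\boxtimes\Ver_p$ this gives
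$$\Fr_{\cT\boxtimes\Ver_p^+}\Big(\bigoplus_iX_i\boxtimes L_i\Big)\cong\bigoplus_i\Fr(X_i)\boxtimes L_i,$$
where on the right $\Fr(X_i)$ occupies the first two factors. By \eqref{eq:FrL} and monoidality, the left side involves only $\triv$ in the middle factor. Hence $\Fr(X_i)$ involves only $\triv$. For an object of $\cT_2$ this means that it lies in $\cT_1$.
\end{proof}

\section{Classification of objects}\label{sec:class}

\subsection{The invariant $\bt(X)$}
Let $\cT$ be Frobenius exact and $X\in\cT_2$. Put $\cT'=\cT\boxtimes\Ver_p$, which is again Frobenius exact.

Suppose that $p$ is odd. By Lemma \ref{lem:T2} we have a tensor functor
$$\Psi:\cT_2\xrightarrow{\ \Fr\ }\cT_1\boxtimes\Ver_p^+\xrightarrow{\ \Fr\boxtimes\id\ }\cT_1\boxtimes\Ver_p^+\subset\cT',$$
and $\Psi(X)=\bigoplus_{i\text{ odd}}((X_i)_+\oplus(X_i)_-)\boxtimes L_i$. For odd $i$ put
$$Z_i=(X_i)_+\boxtimes\triv,\qquad Z_{p-i}=(X_i)_-\boxtimes L_{p-1}.$$
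By Lemma \ref{lem:T1} and \eqref{eq:FrL}, all of $Z_1,\dots,Z_{p-1}$ lie in $\cT'_0$. Moreover
\begin{equation}\label{eq:Psi}
\Psi(X)\cong\bigoplus_{i=1}^{p-1}Z_i\otimes(\triv\boxtimes L_i).
\end{equation}
For $p=2$ take $\Psi=\id$ and $Z_1=X$. In either case define
$$\bt(X)=(\tau(Z_1),\dots,\tau(Z_{p-1}))\in\T^{p-1}.$$
Tensor functors between Frobenius exact categories commute with all these constructions. So they preserve and reflect Verlinde type, and they preserve $\bt(X)$.

\begin{lemma}\label{lem:model}
The categories $\cW_\bt$ and $\cV_\bt$ are Frobenius exact. The objects $X_\bt$ and $V_\bt$ are of Verlinde type, and $\bt(X_\bt)=\bt(V_\bt)=\bt$.
\end{lemma}

\begin{proof}
The forgetful tensor functor $\cV_\bt\to\cW_\bt$ reduces us to $\cW_\bt$ and $X_\bt$. Given finitely many objects of $\cW_\bt$, the equivalences \eqref{eq:E} transport them to $\Rep(GL_{N_1}\times\dots\times GL_{N_{p-1}})\boxtimes\Ver_p$, together with their $p$-th tensor powers and the actions of $\fS_p$. In that category $(-)_+$ is exact, and the natural representations have only trivial and projective summands in their $p$-th tensor powers. Hence $\cW_\bt$ is Frobenius exact and $V_{t_i}\in(\cW_\bt)_0$. Clearly $\tau(V_{t_i})=t_i$. This settles the case $p=2$.

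For odd $p$, formula \eqref{eq:FrL} shows that $X=X_\bt$ is of Verlinde type, with
$$X_i=(V_{t_i})_+\oplus\big((V_{t_{p-i}})_+\otimes L_{p-1}\big)\qquad(i\text{ odd}).$$
So $Z_i=((V_{t_i})_+)_+$ for odd $i$. For even $i$ the same holds up to the factor $L_{p-1}\boxtimes L_{p-1}$, which is invertible of dimension $1$ and has trivial symmetry. Neither this factor nor the tensor functor $(-)_+$ changes $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Suppose that a tensor functor $\cV_\bt\to\cT$ takes $V_\bt$ to $X$. By Lemma \ref{lem:model}, $X$ is of Verlinde type and $\bt=\bt(X)$. This proves (b), and the uniqueness of $\bt$ in (a).

Conversely, let $X$ be of Verlinde type and put $\bt=\bt(X)$. Proposition \ref{prop:T0} gives tensor functors $\cV_{t_i}\to\cT'$ taking $V_{t_i}$ to $Z_i$. Since $k$ is perfect, these functors and the inclusion $\Ver_p\subset\cT'$ combine to a tensor functor $\cW_\bt\to\cT'$ on the Deligne product \cite[Section 5]{D}. By \eqref{eq:Psi} it takes $X_\bt$ to $\Psi(X)$. Applying \ref{U1} to this functor, to $\Psi$ and to the inclusion $\cT_2\subset\cT$, we obtain
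$$\cN(X_\bt)=\cN(\Psi(X))=\cN(X).$$
By Lemma \ref{lem:env}, used in $\cW_\bt$ and in $\cT$,
$$\cV_\bt\simeq\cU(X_\bt)=\cU(X)\simeq\Rep_\cT(GL(X),\epsilon).$$
The existence and uniqueness of the tensor functor $\cV_\bt\to\cT$ now follow from \ref{U2}. \qed

\end{document}
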